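\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

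\title{Long words in subsequences of automatic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\ell$-term correlations of automatic sequences along arithmetic progressions, polynomials and Piatetski-Shapiro sequences decay like $N^{-c/\log\ell}$, with $c$ independent of $\ell$. As a result, all words of length up to $c\log N/\log\log N$ have the expected frequency among the first $N$ terms of the Thue--Morse sequence along any nonlinear polynomial. This length is optimal up to the factor $\log\log N$. For an arbitrary automatic sequence with effective alphabet size $r$, we find $r^\ell$ words of length $\ell$ before position $\ell^{C\ell}$, both along progressions and along $\floor{n^\gamma}$, and we show that the latter subsequence has subword complexity $r^\ell\exp(o(\ell))$.
\end{abstract}

\maketitle

\section{Introduction}

A sequence is $k$-automatic if its $n$-th term is the output of a finite automaton which reads the base-$k$ digits of $n$; see \cite{AS}. Such a sequence has only $O(\ell)$ subwords of length $\ell$, but many more words may turn up in its subsequences. The standard example is the Thue--Morse sequence $t(n)=s_2(n)\bmod 2$, where $s_k$ is the sum of digits in base $k$. Every binary word occurs in $t$ along an arithmetic progression \cite{AFF}.

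Konieczny and M\"ullner \cite{KM} found the general form of this phenomenon. They attached to each automatic sequence $a$ an integer $r$, its \emph{effective alphabet size}, and proved that
\begin{equation}\label{eq:KM}
r^\ell\le p_a^{\mathrm{AP}}(\ell)\le p_a^{\le d}(\ell)\le r^\ell\exp(o(\ell)).
\end{equation}
Here $p_a^{\mathrm{AP}}(\ell)$ counts the words $(a(n+im))_{i<\ell}$ with $m\geq1$, and $p_a^{\le d}(\ell)$ counts the words $(a(P(i)))_{i<\ell}$, where $P$ is a polynomial of degree at most $d$ with $P(\NN_0)\subseteq\NN_0$.

It is harder to find all of these words in a single subsequence. Drmota, Mauduit and Rivat \cite{DMR} proved that $(t(n^2))_n$ is normal and conjectured the same for polynomials of higher degree. M\"ullner \cite{Mu18} extended their theorem to block-additive sequences, and M\"ullner and Spiegelhofer \cite{MS} proved that $(t(\floor{n^\gamma}))_n$ is normal for $1<\gamma<3/2$. Frequencies of single letters, the subject of Gelfond's third problem \cite{Ge}, are known along squares \cite{MR,ADM}, for $t$ along cubes \cite{Sp23} and along $\floor{n^\gamma}$ with $\gamma<2$ \cite{Sp20}, and for sums of digits in bases that are large in terms of the degree (see \cite{DMuR}). Synchronising sequences, for which $r=1$, have subexponential subword complexity along $\floor{n^\gamma}$ \cite{DDMSS}.

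The equidistribution results above concern words of fixed length. We ask how long the words can be. A prefix of length $N$ has room for at most $N$ words, so the natural limit is $\ell\asymp\log N$. The known error terms have the form $N^{-c(\ell)}$, along squares \cite{DMR} as well as along progressions \cite{Ko,BKM}, and to approach the natural limit one needs $c(\ell)$ to be almost independent of $\ell$. The only result of comparable strength that we know of is due to Parshina \cite{Pa}. By an explicit construction, she showed that for prime $k$ each word of length $\ell$ occurs in $s_k\bmod k$ along a progression whose difference has $O(\ell\log\ell)$ digits.

We show that one can always take $c(\ell)\gg1/\log\ell$.

\begin{definition}
A sequence $f\colon\NN_0\to\CC$ is \emph{balanced} if $\sum_{n<N}f(qn+b)=o(N)$ for all $q\ge1$, $b\ge0$. A function $\varphi$ is \emph{admissible} of degree $\gamma$ if it is a polynomial of degree $\gamma\ge2$ with $\varphi(\NN_0)\subseteq\NN_0$, or if $\varphi(x)=x^\gamma$ with $\gamma>1$ not an integer.
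\end{definition}

\begin{alphatheorem}\label{thm:A}
Let $\mathcal F$ be a finite family of $1$-bounded $k$-automatic sequences and let $\varphi$ be admissible. There exist $c,C>0$ such that for all $N\ge1$, $\ell\ge2$ and $f_0,\dots,f_{\ell-1}\in\mathcal F$, at least one of which is balanced, we have
\begin{align}
\Big|\frac1{N^2}\sum_{n,m<N}\ \prod_{i<\ell}f_i(n+im)\Big|&\le C^\ell N^{-c/\log\ell},\label{eq:A1}\\
\Big|\frac1N\sum_{n<N}\ \prod_{i<\ell}f_i\big(\floor{\varphi(n+i)}\big)\Big|&\le C^\ell N^{-c/\log\ell}.\label{eq:A2}
\end{align}
\end{alphatheorem}

Call a sequence $a$ over a finite alphabet $\Omega$ \emph{totally equidistributed} if there are numbers $\alpha_\omega>0$ such that $1_{a=\omega}-\alpha_\omega$ is balanced for each $\omega\in\Omega$. Examples include the Thue--Morse and Rudin--Shapiro sequences, and $s_k\bmod m$ when $\gcd(m,k-1)=1$ \cite{Ge}.

\begin{corollary}\label{cor:freq}
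Let $a$ be automatic and totally equidistributed, and let $\varphi$ be admissible. There is $c>0$ such that, uniformly in $\ell\le c\log N/\log\log N$ and $x\in\Omega^\ell$,
\[
\#\{n<N : a(\floor{\varphi(n+i)})=x(i)\text{ for all }i<\ell\}
=\big(1+O(N^{-c/\log\log N})\big)N\prod_{i<\ell}\alpha_{x(i)}.
\]
\end{corollary}

Taking $\ell$ bounded, one obtains normality along every admissible function, and in particular the conjecture from \cite{DMR}. The full range of $\ell$ gives a strong quantitative form of normality.

\begin{corollary}\label{cor:disc}
Let $\varphi$ be admissible and $\xi=\sum_{n\ge0}t(\floor{\varphi(n)})2^{-n-1}$. Then the points $(2^n\xi\bmod1)_{n<N}$ have discrepancy $O(N^{-c/\log\log N})$ for some $c>0$.
\end{corollary}

For general automatic sequences, Theorem \ref{thm:A} locates the words counted in \eqref{eq:KM}. It also shows that they all occur in each Piatetski-Shapiro subsequence.

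\begin{alphatheorem}\label{thm:B}
Let $a$ be an automatic sequence with effective alphabet size $r$, and let $\gamma>1$ be a non-integer. There are a set $\Theta$ of $r$ letters and a constant $C$ such that for $\ell\ge2$ each word in $\Theta^\ell$ occurs
\begin{enumerate}
\item in $a$ along an arithmetic progression contained in $[0,\ell^{C\ell}]$;
\item as a subword of $(a(\floor{n^\gamma}))_n$ starting at a position $n\le\ell^{C\ell}$.
\end{enumerate}
Moreover, $(a(\floor{n^\gamma}))_n$ has $r^\ell\exp(o(\ell))$ subwords of length $\ell$.
\end{alphatheorem}

\begin{remark}
By counting, $\ell^{C\ell}$ cannot be replaced by a quantity that is $o(r^{\ell/2})$. We do not know whether the factor $\log\ell$ in Theorem \ref{thm:A} can be removed. Doing so would close the remaining gap here and in Corollary \ref{cor:freq}.
\end{remark}

To prove \eqref{eq:A1}, we gain a constant factor from every $O(\log\ell)$ digits. We compare four perturbations of $n$, in the spirit of Dolgopyat's non-integrability argument \cite{Do}. Their size is tuned so that, with probability bounded from below, exactly one of the $\ell$ terms distinguishes between them. This requires only pairwise independence of the terms, an idea which appears in Thorup's work on hashing \cite{Th}. To deduce \eqref{eq:A2}, we remove all digits of $\varphi(n)$ outside a short window. Such elimination was introduced by Mauduit and Rivat \cite{MR} and iterated for linear functions by Spiegelhofer \cite{Sp20,Sp23}. Proposition \ref{prop:box} makes it available in every degree, with a number of steps independent of $\ell$.

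\subsection*{Notation}
For real $N>0$ we let $[N]$ be the set of integers $0\le n<N$. We write $\TT=\RR/\ZZ$, $e(x)=\exp(2\pi ix)$, and $\norm x$ for the distance from a real number $x$ to $\ZZ$. The word formed by the last $L$ base-$k$ digits of $\floor x$, padded with zeros, is $(x)_L$; the integer encoded by a word $w$ is $[w]_k$. A map is $1$-bounded if its modulus is at most $1$. The positive constants $c$ and $C$ may change from line to line.

\section{Preliminaries}

\subsection{Automata}
A single automaton which ignores leading zeros computes all sequences in $\mathcal F$. Its transitions give a morphism $w\mapsto\cl w$ from non-empty words to a finite semigroup $\cS$, and $1$-bounded maps $F_f\colon\cS\to\CC$ with $f([w]_k)=F_f(\cl w)$. Some power of the set of images of digits is equal to its own square. Replacing $k$ with the corresponding power, we may assume that \emph{each element of $\cS$ is the image of a single digit}.

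Let $\iota$ be an idempotent in the minimal ideal of $\cS$. It is standard that $G=\iota\cS\iota$ is a group with identity $\iota$. (It plays the role of the groups used in \cite{Mu17,BKM}.) Fix a digit $*$ with $\cl*=\iota$, which we call the \emph{marker}. Put $\pi(w)=\iota\cl w\iota\in G$, and let $\pi$ of the empty word be $\iota$. For any digit $\mathtt d$ with $\cl{\mathtt d}\in G$, and in particular for the marker,
\begin{equation}\label{eq:split}
\pi(u\,\mathtt d\,v)=\pi(u)\cl{\mathtt d}\pi(v).
\end{equation}

We call $F\colon\cS\to\CC$ \emph{balanced} if $\EE_{n\in[k^L]}F(\mu\cl{(n)_L}\nu)e(\theta n)\to0$ as $L\to\infty$, for all $\mu,\nu\in\cS$ and all rational $\theta$. If $f$ is balanced then so is $F_f$, since $\mu$ and $\nu$ are images of digits. If $F$ is balanced then so is each map $s\mapsto F(\mu s\nu)$. An irreducible unitary representation $\rho$ of $G$ is \emph{degenerate} if for each $L$ the matrix $\rho\big(\pi((n)_L)\pi((n+1)_L)^{-1}\big)$ is independent of $n\in[k^L-1]$.

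\begin{lemma}\label{lem:deg}
If $F$ is balanced and $\rho$ is degenerate then $\EE_{g\in G}F(\mu g\nu)\rho(g)^{-1}=0$ for all $\mu,\nu\in\cS$.
\end{lemma}
\begin{proof}
Put $g_n=\pi((n)_L)$. By degeneracy, $\rho(g_n)$ has period $\#G$ in $n\in[k^L]$. For $g\in G$ we have $\mu gg_n\nu=\mu g\cl{(n)_L}\iota\nu$, so $\EE_nF(\mu gg_n\nu)\rho(gg_n)^{-1}\to0$ as $L\to\infty$. The average of this expression over $g$ is the matrix in the statement.
\end{proof}

\subsection{Higher order Fourier analysis}
Let $\Xi_1,\dots,\Xi_M$ be independent random variables, $M\ge2$, and let $\Psi$ be a bounded function of them. Its box norm is given by
\[
\norm\Psi_\square^{2^M}=\EE\prod_{\omega\in\{0,1\}^M}\mathcal C^{|\omega|}\Psi(\Xi_1^{\omega_1},\dots,\Xi_M^{\omega_M}),
\]
where $\Xi_a^0,\Xi_a^1$ are independent copies of $\Xi_a$ and $\mathcal C$ is complex conjugation. If each $\Psi_a$ is $1$-bounded and does not depend on $\Xi_a$, then the Cauchy--Schwarz inequality gives (see \cite{Tao})
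\begin{equation}\label{eq:box}
|\EE\,\Psi\Psi_1\cdots\Psi_M|\le\norm\Psi_\square.
\end{equation}
Suppose that $\Psi=g(x+\Xi_1+\dots+\Xi_M)$ with $g\colon\TT\to\CC$. When the $\Xi_a$ are uniform on $\TT$, the box norm is the Gowers norm $\norm g_{U^M}$. When they have densities bounded by $W$, we have
\begin{equation}\label{eq:dom}
\norm\Psi_\square^{2^M}\le W^{2M}\norm g_{U^M}^{2^M}.
\end{equation}
Indeed, for fixed $\Xi_a^0,\Xi_a^1$ the average over the other variables is non-negative, so the laws can be replaced by the uniform one in turn.

\subsection{Exponential sums}
We use three standard facts.

\emph{Weyl's inequality} \cite[Prop.\ 4.3]{GT}. If $R(u)=\sum_{s\le d}R_su^s$ is a real polynomial and $|\EE_{u\in[U]}e(R(u))|\ge\delta$, where $\delta\le1/2$, then there is $1\le q\le\delta^{-C}$ with $\norm{qR_s}\le\delta^{-C}U^{-s}$ for $1\le s\le d$. Here $C=C(d)$.

\emph{Recurrence} \cite{Sch}. For real $\xi_1,\dots,\xi_t$ and $W\ge2$ there is $1\le q\le W^{C}$ with $\norm{\xi_iq^D}\le1/W$ for all $i$. Here $C=C(D,t)$.

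\emph{Fej\'er's bound.} If $\Xi$ is a random element of $\TT$ and $|\EE e(m\Xi)|\ll1/H$ for $1\le m\le H$, then $\Xi$ lies in any given arc of length $1/H$ with probability $O(1/H)$.

\begin{lemma}\label{lem:small}
There is $C=C(d)$ with the following property. Let $\delta\le1/2$, $\e\le\delta/4$ and $U\ge\delta^{-C}$. If $\norm{R(u)}\le\e$ for at least $\delta U$ values $u\in[U]$, then there is $1\le q\le\delta^{-C}$ with $\norm{qR_s}\le\delta^{-C}\e U^{-s}$ for $0\le s\le d$.
\end{lemma}
\begin{proof}
The Erd\H os--Tur\'an inequality gives $1\le m\ll1/\delta$ with $|\EE e(mR(u))|\gg\delta^2$. By Weyl's inequality there is $q\le\delta^{-O(1)}$ such that, after reducing its coefficients modulo $1$, $qR(u)$ becomes $R'(u/U)$, where $R'$ has coefficients of size $\delta^{-O(1)}$. Hence for some integer $b$ we have $|R'(u/U)-b|\le q\e$ for $\delta^{O(1)}U$ values of $u$. Interpolating at $d+1$ of them which are $\delta^{O(1)}U$ apart, we see that the coefficients of $R'-b$ have size at most $\delta^{-O(1)}\e$.
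\end{proof}

Let $\varphi$ be admissible of degree $\gamma$. Put $\varphi_s=\varphi^{(s)}/s!$ and $d=\lceil2\gamma\rceil+2$.

\begin{lemma}\label{lem:taylor}
There is $C=C(\varphi)$ with the following property. Let $R=\sum_{s=s_0}^d\theta_s\varphi_s$, where $0\le s_0<\gamma$ and $|\theta_s|\le N$, and let $2\le H\le N^{1/C}$. Suppose that
\[
\norm{q\theta_{s_0}}\ge H^CN^{s_0-\gamma}\qquad(1\le q\le H^C);
\]
for non-integer $\gamma$ it is enough that $|\theta_{s_0}|\ge H^CN^{s_0-\gamma}$. Then $|\sum_{n\in J}e(mR(n))|\le N/H$ for all intervals $J\subseteq[N,2N)$ and $1\le m\le H$. In particular, for random $n\in[N,2N)$, $R(n)$ lies in a given arc of length $1/H$ with probability $O(1/H)$.
\end{lemma}
\begin{proof}
If $\varphi$ is a polynomial then $R$ has degree $\gamma-s_0$, and its leading coefficient is a fixed non-zero rational multiple of $\theta_{s_0}$. Intervals with at most $N/H$ elements are trivial, and for the others we apply Weyl's inequality.

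Otherwise, write $mR(x)=T\psi(x/N)$, where $\psi(x)=\sum_sb_sx^{\gamma-s}$, $\max|b_s|\asymp1$ and $H^C\le T\le N^{\gamma+2}$. Pick $j\ge1$ with $N^{j-3/2}<T\le N^{j-1/2}$. The function $x^{d+j-\gamma}\psi^{(j)}(x)$ is a polynomial of degree at most $d$ with largest coefficient $\asymp1$. After removing from $[1,2]$ a bounded number of intervals of length $c/H$, we are left with $O(1)$ intervals on which $\psi^{(j)}$ is monotone and $H^{-d}\ll|\psi^{(j)}|\ll1$. On each of them the sum is $O(H^dN/T)$ by the Kusmin--Landau inequality if $j=1$, and $O(H^{O(1)}N^{1-c})$ by van der Corput's derivative test \cite[Thm.\ 5.13]{Ti} if $j\ge2$.
\end{proof}

Before turning to the main theorems, we deduce the corollaries.

\begin{proof}[Proof of Corollaries \ref{cor:freq} and \ref{cor:disc}]
We may assume $\ell\geq2$. Write $1_{a=\omega}=\alpha_\omega+(1_{a=\omega}-\alpha_\omega)$, expand the product over $i<\ell$ and apply \eqref{eq:A2}, with the constant sequence included in $\mathcal F$. The relative error is $O(C^\ell N^{-c/\log\ell})$, which proves Corollary \ref{cor:freq}. For Corollary \ref{cor:disc}, approximate an interval by dyadic intervals of length $2^{-\ell}$, where $\ell=\floor{c\log N/\log\log N}$.
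\end{proof}

\section{Linear case}

In this section we prove \eqref{eq:A1}. We treat general systems of linear forms, since they are needed later.

\begin{proposition}\label{prop:linear}
Let $\psi_i(X)=X_0+\sum_{b=1}^D\lambda_{i,b}X_b+r_i$ for $1\le i\le m$, where $r_i\in\NN_0$ and the vectors $\lambda_i\in\NN_0^D$ are distinct. Let $H\ge m$ and $H\ge2+\sum_b\lambda_{i,b}$ for all $i$. Let $F_i\colon\cS\to\CC$ be $1$-bounded, with $F_1$ balanced. Then for $L'\ge L$,
\[
\Big|\EE_{X\in[k^L]^{D+1}}\prod_{i=1}^mF_i\big(\cl{(\psi_i(X))_{L'}}\big)\Big|\le C^m\exp(-cL/\log H),
\]
where $c$ and $C$ depend only on the morphism $\cl\cdot$.
\end{proposition}

\begin{proof}
Let $\tau=c_2/16m$, where the small constant $c_2$ is specified below. Let $B\asymp\log H$ be a multiple of $8$. Each event which we call \emph{rare} will have probability $O(H^2\exp(-cB))$, and we take $B/\log H$ so large that this is at most $\tau$.

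\emph{Step 1: cutting the words.} For $t<T=\floor{L/B}$, the $t$-th \emph{segment} of an integer $x$ is $x^{(t)}=\floor{x/k^{tB}}\bmod k^B$. The tuples $X^{(t)}$ are independent. To compute the $t$-th segment of $\psi_i(X)$, one adds a carry smaller than $H$ to
\[
y_{i,t}=X_0^{(t)}+\sum_b\lambda_{i,b}X_b^{(t)}+r_i^{(t)}.
\]
Call an odd index $t$ a \emph{cut} if for each $i$ the residue of $y_{i,t}$ modulo $k^{B/2}$ is less than $k^{B/2}-H$, and $y_{i,t}$ has a marker at a position in $[B/2,B)$. Since $y_{i,t}$ is uniform modulo $k^B$, it is rare for a given odd $t$ not to be a cut. At a cut, the outgoing carry and the upper half of the segment of $\psi_i$ depend only on $X^{(t)}$. We select the highest marker in this half.

Condition on the odd segments of $X$, and suppose that there are $n\ge1$ cuts. The selected markers give factorisations
\[
(\psi_i(X))_{L'}=U_i*V_{i,1}*\dots*V_{i,n-1}*U_i',
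\]
in which the tuples $(U_i)_i,(V_{i,1})_i,\dots,(V_{i,n-1})_i,(U_i')_i$ are conditionally independent. The image of this word in $\cS$ is $\cl{U_i*}g\cl{*U_i'}$ with $g=\pi(V_{i,1})\cdots\pi(V_{i,n-1})$. By Fourier inversion on $G$,
\[
F_i(\cl{U_i*}g\cl{*U_i'})=\sum_{\rho_i}\dim\rho_i\cdot\tr(A_{i,\rho_i}\rho_i(g)),
\]
where the matrices $A_{i,\rho_i}$ have operator norm at most $1$. By Lemma \ref{lem:deg}, only non-degenerate $\rho_1$ occur. Thus the conditional expectation of the product is bounded in modulus by
\begin{equation}\label{eq:fourier}
\sum_{\rho}(\dim\rho)^2\prod_{b<n}\Big\|\EE\,\rho\big((\pi(V_{i,b}))_i\big)\Big\|,
\end{equation}
where $\rho=\rho_1\otimes\dots\otimes\rho_m$ runs over the irreducible representations of $G^m$ with $\rho_1$ non-degenerate. Note that $\sum_\rho(\dim\rho)^2\le\#G^m$.

Fix such a $\rho$, and an index $t\equiv2\bmod4$ with $t+1<T$. Let $\mathcal G$ be the event that $t-1$ and $t+1$ are cuts. On $\mathcal G$, let $V_i$ be the word between the corresponding markers, let $g(X)=(\pi(V_i))_i$, and let $\mathcal N_t$ be the corresponding factor in \eqref{eq:fourier}. Outside $\mathcal G$ put $\mathcal N_t=1$. Since $\mathcal N_t$ depends only on $X^{(t\pm1)}$, these random variables are independent. The probability that there are no cuts is at most $\tau^{\floor{T/2}}$. It therefore suffices to prove that
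\begin{equation}\label{eq:gap}
\EE\,\mathcal N_t\le1-c.
\end{equation}

\emph{Step 2: choice of scale.} For $z\in\ZZ/k^B\ZZ$ write $\pi(z)=\pi((z)_B)$. Put $\alpha=k^{B/2}$ and $\partial(z)=\pi(z)\pi(z+\alpha)^{-1}$. Given a positive multiple $\beta$ of $k^{B/8}$, call $z$ \emph{$i$-active} if $\rho_i(\partial(z))\ne\rho_i(\partial(z+\beta))$. Let $p_i(\beta)$ be the proportion of $i$-active $z$. Clearly
\[
p_i(\beta+\beta')\le p_i(\beta)+p_i(\beta').
\]
Apart from a rare event, $z$ has a digit other than $k-1$ in $[B/8,B/4)$ and a marker in $[B/4,B/2)$. Adding $k^{B/8}$ then changes only digits below this marker, and adding $\alpha$ only digits above it. By \eqref{eq:split}, $p_i(k^{B/8})\le\tau$.

On the other hand, $\rho_1$ is non-degenerate. So there are $h=O(1)$ and $n<n'<k^h-1$ at which $\rho_1\big(\pi((n)_h)\pi((n+1)_h)^{-1}\big)$ takes different values. Let $\beta_0=(n'-n)\alpha$. By \eqref{eq:split}, each $z$ whose digits in $[B/2-1,B/2+h]$ spell $*(n)_h*$ is $1$-active for $\beta_0$. Hence $p_1(\beta_0)\ge c_0$ for a constant $c_0>0$.

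Let $c_1$ be the least value of $\frac2k(1-\operatorname{Re}\tr\rho'(g)/\dim\rho')$ over irreducible representations $\rho'$ of $G$ and $g\notin\ker\rho'$. Put $c_2=\min(c_0,c_1/64)$. Let $\beta$ be the least multiple of $k^{B/8}$ with $\sum_ip_i(\beta)\ge c_2$. Then $\beta\le\beta_0\ll k^{B/2}$ and, writing $p_i=p_i(\beta)$,
\begin{equation}\label{eq:scale}
c_2\le\sum_ip_i\le2c_2.
\end{equation}

\emph{Step 3: four perturbations.} On $\mathcal G$, choose unit vectors $v,v'$, depending only on $X^{(t\pm1)}$, such that $\mathcal N_t$ is the conditional expectation of the inner product of $\rho(g(X))v$ and $v'$. Then
\[
\EE\,1_{\mathcal G}\norm{\rho(g(X))v-v'}^2=2\,\EE(1-\mathcal N_t).
\]
Let $X^a$ be obtained from $X$ by adding $a$ to $X_0^{(t)}$ modulo $k^B$. This preserves the law of $X$ and all other segments. Put
\[
\Delta=(\Delta_i)_i=g(X)\,g(X^\alpha)^{-1}g(X^{\alpha+\beta})\,g(X^\beta)^{-1}.
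\]
By unitarity and the triangle inequality,
\begin{equation}\label{eq:upper}
\EE\,1_{\mathcal G}\norm{\rho(\Delta)v'-v'}^2\le32\,\EE(1-\mathcal N_t).
\end{equation}

Let $z_i$ be the $t$-th segment of $\psi_i(X)$. The $z_i$ are uniform and pairwise independent. Indeed, given $\psi_i\bmod k^L$, the residue $\psi_{i'}\bmod k^L$ is uniform on a coset of the subgroup generated by a divisor of $k^L$ not exceeding $H$, and this divisor divides $k^B$.

Let $\mathcal E$ be the event that the residues of $X_0^{(t)},z_1,\dots,z_m$ modulo $k^{5B/8}$ are less than $k^{5B/8}-\alpha-\beta$, and that each $z_i$ has a marker in $[0,B/8)$ and another in $[5B/8,3B/4)$. Its complement is rare. On $\mathcal G\cap\mathcal E$ the four perturbations change only the digits between these two markers, so
\[
V_i(X^a)=W_i*Z_i^a*W_i',\qquad a\in\{0,\alpha,\beta,\alpha+\beta\}.
\]
Consequently $\Delta_i=\pi(W_i)D_i\pi(W_i)^{-1}$, where
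\[
D_i=\pi(Z_i^0)\pi(Z_i^\alpha)^{-1}\pi(Z_i^{\alpha+\beta})\pi(Z_i^\beta)^{-1}.
\]
In the same way, $\partial(z_i)\partial(z_i+\beta)^{-1}$ is conjugate to $D_i$. Thus $\rho_i(\Delta_i)$ differs from the identity exactly when $z_i$ is $i$-active. Let $\chi_i$ be the indicator of the latter event, and let $\rho_i$ act on the $i$-th factor of the tensor product. On $\mathcal G\cap\mathcal E$ we have
\begin{equation}\label{eq:isolate}
\norm{\rho(\Delta)v'-v'}^2\ge\sum_i\norm{\rho_i(\Delta_i)v'-v'}^2-4\sum_{i\ne i'}\chi_i\chi_{i'}.
\end{equation}
This is an equality if at most one index is active, and otherwise the right-hand side is not positive.

Fix $i$, and suppose that $\mathcal G$ holds. Condition on the odd segments and on $X_b^{(t)}$ for $b\ge1$. Then $z_i\equiv X_0^{(t)}+w\bmod k^B$ for a fixed $w\in[k^B]$, and the outgoing carry is a constant plus $1_{z_i<w}$. Condition further on all digits of $z_i$ except the digit $\mathtt d$ at position $3B/4$. This determines $\mathcal E$ and $D_i$. It also determines the outgoing carry, except in the rare event that $z_i$ and $w$ agree above that position. So $W_i=W\,\mathtt d\,W'$ with fixed $W,W'$ and uniform $\mathtt d$. Since each element of $G$ is the image of a digit, \eqref{eq:split} shows that $\pi(W_i)$ takes each value in $G$ with probability at least $1/k$. By Schur's lemma, the average of the conjugates of $\rho_i(D_i)$ is the scalar $\tr\rho_i(D_i)/\dim\rho_i$. Hence, if $z_i$ is $i$-active, the conditional mean of $\norm{\rho_i(\Delta_i)v'-v'}^2$ is at least $c_1$. It follows that
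\[
\EE\,1_{\mathcal G\cap\mathcal E}\norm{\rho_i(\Delta_i)v'-v'}^2\ge c_1(p_i-4\tau).
\]
Combining this with \eqref{eq:scale}, \eqref{eq:upper}, \eqref{eq:isolate} and $\EE\chi_i\chi_{i'}=p_ip_{i'}$, we obtain
\[
32\,\EE(1-\mathcal N_t)\ge c_1(c_2-4m\tau)-16c_2^2\ge c_1c_2/2.
\]
This is \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:A1}]
Up to a proportion $O(N^{-1/2})$, partition $[N]^2$ into squares of side $k^L\asymp N^{1/2}$. On each square apply Proposition \ref{prop:linear}, with $H=\ell+1$ and with $L'$ large enough to include all digits.
\end{proof}

\begin{corollary}\label{cor:gowers}
Fix $M\ge2$. Let $F_0,\dots,F_{\ell-1}\colon\cS\to\CC$ be $1$-bounded, one of them balanced, and put $g_y(x)=\prod_{i<\ell}F_i(\cl{(k^L(x+iy))_L})$ for $x,y\in\TT$. Then
\[
\int_\TT\norm{g_y}_{U^M}^{2^M}\,dy\le C^\ell\exp(-cL/\log\ell).
\]
\end{corollary}
\begin{proof}
The left-hand side is the integral of a product over the $2^M\ell$ forms $x+iy+\omega\cdot h$, where $h\in\TT^M$. Fix the fractional parts of $k^Lx$, $k^Ly$ and $k^Lh_a$, and apply Proposition \ref{prop:linear} to their integer parts.
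\end{proof}

\section{Nonlinear case}

In this section we prove \eqref{eq:A2}. By dyadic decomposition, it is enough to average over a uniformly random integer $n\in[N,2N)$. We may assume that $N$ is large and $\ell\le\log N$, since otherwise the bound is trivial. Put $\sigma_0=\min(1,\gamma-1)/10$ and choose digit positions $J_0<J_1<J_2$ with
\[
k^{J_0}\asymp N^{\gamma-1-7\sigma_0},\qquad k^{J_1}\asymp N^{\gamma-1-4\sigma_0},\qquad k^{J_2}\asymp N^{\gamma-1+4\sigma_0}.
\]
For $0\le h\le3N^{\sigma_0}$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\varphi(n+h)=\sum_{s\le d}\varphi_s(n)h^s+O(N^{-1})=\varphi(n)+\varphi_1(n)h+O(N^{-\sigma_0}k^{J_0}).
\end{equation}
Thus $\varphi$ is essentially linear in the digits above $J_0$. The window we keep will lie just below $J_1$.

\subsection{Digit blocks and free numbers}
For an interval of positions $I=[j,j')$ and $x\in\RR$, put $|x|_I=k^{j'-j}\norm{x/k^{j'}}$. This quantity is subadditive in $x$, is at most $|x|/k^j$, and does not increase when $I$ is replaced by a subinterval. For empty $I$ we set $|x|_I=0$.

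\begin{lemma}\label{lem:carry}
Let $I=[j,j')$ with $k^j\le N^{\gamma-1/2}$, and let $\delta\ge1/N$. With probability $1-O(\delta^c)$, each $x$ with $|x-\varphi(n)|_I\le\delta$ has the same digits in $I$ as $\varphi(n)$. If $\varphi$ is a polynomial and $k^j\delta<1$, we require here that $x\in\ZZ$.
\end{lemma}
\begin{proof}
In the last case $x\equiv\varphi(n)\bmod k^{j'}$. Otherwise, the digits agree unless $\norm{\varphi(n)/k^j}\le\delta$, and we apply Lemma \ref{lem:taylor} with $\theta_0=k^{-j}$ and $H=\delta^{-c}$.
\end{proof}

We will construct directions along which given blocks of digits stay constant. To make sure that the window does not stay constant as well, we keep track of a Diophantine condition. Let $\eta>0$ be a small constant, chosen last. None of the exponents below depends on $\eta$, and all statements hold once $\eta$ is small enough in terms of them. An event is \emph{likely} if it has probability $1-O(N^{-\eta/2})$.

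Let $\beta\in\RR$ and let $\Gamma$ be a family of real numbers. All such families will have bounded size, on which the constants may depend. A \emph{relation of height $H$} for $(\beta,\Gamma)$ is a number
\[
m\beta+k^{-j}\sum_{\xi\in\Gamma}m_\xi\xi,\qquad 1\le m\le H,\quad|m_\xi|\le H,\quad0\le j\le J_0,
\]
with integers $m,m_\xi,j$. We say that $\beta$ is \emph{$A$-free from $\Gamma$} if each relation $\lambda$ of height $H$ satisfies $\norm\lambda>H^{-A}$, for all $N^\eta\le H\le N^{1/A}$. If $\Gamma=\emptyset$, we simply say \emph{$A$-free}. At the cost of doubling $A$, it is enough to check this for powers of two $H\in[N^\eta,2N^{1/A}]$. At the same cost we may add to $\Gamma$ sums of boundedly many of its elements.

\begin{lemma}\label{lem:adjoin}
Given $A,E\ge1$ and $\upsilon>0$, there is $A'$ with the following property. Let $u$ be uniform on $[U]$, where $U\ge N^\upsilon$, and let $\Gamma'$ be any family.
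\begin{enumerate}
\item If $\beta$ is $A$-free from $\Gamma$, then it is likely that $\beta$ is $A'$-free from $\Gamma\cup\bigcup_{1\le s\le E}u^s\Gamma'$.
\item If all relations $\lambda$ of height $N^\upsilon$ for $(\beta,\Gamma)$ satisfy $\norm\lambda>1/U$, then it is likely that $u\beta$ is $A'$-free from $u\Gamma\cup\bigcup_{0\le s\le E,\,s\ne1}u^s\Gamma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $O(H^b\log N)$ new relations of height $H$, where $b$ is bounded, and each is a polynomial $R(u)$. Suppose that $\norm{R(u)}\le H^{-A'}$ with probability at least $H^{-b-1}$. Lemma \ref{lem:small} gives $q\le H^C$ with $\norm{qR_0}\le H^{C-A'}$ and $\norm{qR_1}\le H^{C-A'}/U$. In case (i) $qR_0$, and in case (ii) $qR_1$, is a relation of height $H^{C+1}$ for $(\beta,\Gamma)$. For large $A'$ this contradicts the hypothesis. Summing over the relations and over dyadic $H$, the probability of failure is $O(N^{-\eta}\log N)$.
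\end{proof}

\begin{lemma}\label{lem:Q}
Given $A\ge1$, $\sigma>0$ and $1\le D\le d$, there are $0<\upsilon'<\upsilon<\sigma/10$ with the following property. Let $U=N^\upsilon$, and let $I\subseteq[0,J_0)$ be an interval with $k^{|I|}\le U$. For each $\Gamma$ there is a random $Q\in[N^{\sigma/2}]$ such that:
\begin{enumerate}
\item $|\xi Q^D|_I\le U^{-3d}$ for all $\xi\in\Gamma$;
\item if $\beta$ is $A$-free from $\Gamma$, then it is likely that $\norm{\lambda Q}>1/U$ for all relations $\lambda$ of height $N^{\upsilon'}$ for $(\beta,\Gamma)$ if $D\ge2$, and for $(\beta,\emptyset)$ if $D=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=[j,j')$, $W=U^{3d+1}$ and $V=N^{\sigma/2}$. Choose $Q\in[V]$ with probability proportional to
\[
w(Q)=\prod_{\xi\in\Gamma}\max\big(0,1-W\norm{\xi Q^D/k^{j'}}\big).
\]
Then (i) holds. By recurrence, each integer $v$ has a multiple $qv$ with $1\le q\le W^{O(1)}$ and $w(qv)\gg1$. Hence $w$ has mean at least $W^{-C_1}$ on $[V]$ when $\upsilon$ is small.

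Expand $w(Q)=\sum_\theta c_\theta e(\theta Q^D)$, where $\theta=k^{-j'}\sum_\xi n_\xi\xi$. The coefficients are non-negative and sum to $1$, and those with $\max|n_\xi|>W^{C_1+2}$ contribute $O(W^{-C_1-1})$. Consider one of the other $\theta$, a relation $\lambda$ as in (ii), and $1\le h\le U$. The linear coefficient of $h\lambda Q+\theta Q^D$ is a relation of height $W^{O(1)}$ for $(\beta,\Gamma)$, both when $D=1$ and when $D\ge2$. If
\[
\big|\EE_{Q\in[V]}\,e(h\lambda Q+\theta Q^D)\big|>W^{-C_1-1},
\]
then Weyl's inequality produces a relation of height $W^{O(1)}$ within $W^{O(1)}/V$ of an integer. This contradicts $A$-freeness when $\upsilon$ is small.

Thus $|\EE e(h\lambda Q)|\ll1/U$ for our random $Q$, and by Fej\'er's bound $\norm{\lambda Q}\le1/U$ has probability $O(1/U)$. We take $\upsilon'$ so small that there are at most $U^{1/2}$ relations to consider.
\end{proof}

\subsection{Construction of boxes}
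The next result covers the digits of a polynomial by blocks, each of which is nearly constant in one direction of a box. The top-degree term is removed from each block by a separate variable. These variables are given rapidly decreasing ranges, so that each can treat the later ones as small parameters.

\begin{proposition}\label{prop:box}
Given $0\le D\le d$, $t\ge0$, $A\ge1$ and $\sigma>0$, there are $M\ge1$, $0<\e\le\sigma/2$ and $A'$ such that each interval $I\subseteq[0,J_0)$ has a partition into possibly empty intervals $I_1,\dots,I_M$ with the following property.

Let $\Phi(y,z)$, $z\in\RR^t$, be a real polynomial of total degree at most $d$ and of degree at most $D$ in $y$. Let $\Gamma$ consist of the coefficients of its monomials which involve $y$. There is a random affine form $\Lambda(x)=K_0+\sum_{a=1}^MK_ax_a$ with coefficients in $\NN_0$ such that:
\begin{enumerate}
\item for each fixed $x\in[N^\e]^M$ we have $\Lambda(x)\le2N^\sigma$, and the law of $\Lambda(x)$ is within $O(N^{-\e})$ of the uniform law on $[N^\sigma]$ in total variation;
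\item if $x,x'\in[N^\e]^M$ differ only in coordinate $a$, and $z\in[N^\e]^t$, then
\[
|\Phi(\Lambda(x),z)-\Phi(\Lambda(x'),z)|_{I_a}\ll N^{-\e};
\]
\item if $\beta$ is $A$-free from $\Gamma$, then it is likely that $K_1\beta,\dots,K_M\beta$ are $A'$-free.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $D$. For $D=0$ take $M=1$, $K_1=1$, $\e=\sigma/2$, and $K_0$ uniform.

Let $D\ge1$ and take $U=N^\upsilon$ from Lemma \ref{lem:Q}. Split $I$ into a fixed number $p$ of intervals $I^{(i)}$ with $k^{|I^{(i)}|}\le U$. Choose independently the integers $Q_i$ which the lemma provides for $I^{(i)}$, uniform $\kappa_i\in[U]$, and uniform $y_0\in[N^\sigma]$. Put $u_i=Q_i\kappa_i$ and $\sigma_1=\upsilon$.

We construct forms $\Lambda_1,\dots,\Lambda_p$ in disjoint groups of variables $x^{(1)},\dots,x^{(p)}$. Once $\Lambda_1,\dots,\Lambda_{i-1}$ and $\sigma_i$ are given, consider
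\[
\Phi\Big(y_0+\sum_{j<i}u_j\Lambda_j(x^{(j)})+\sum_{j\ge i}u_jy_j,\ z\Big).
\]
Let $\Phi_i$ be obtained from this polynomial by deleting the monomials divisible by $y_i^D$. We regard $y_i$ as its main variable, and $z$, $x^{(j)}$ for $j<i$, and $y_j$ for $j>i$ as parameters. Apply the inductive hypothesis to $\Phi_i$ and $I^{(i)}$, with the exponent $\sigma_i$ and a constant $A_i$ specified below. We obtain a partition of $I^{(i)}$, an exponent $\e_i$ and a form $\Lambda_i'$. Then choose a new uniform $\kappa_i'\in[N^{\e_i/2}]$, and put
\[
\Lambda_i(x)=\Lambda_i'(\kappa_i'x),\qquad\sigma_{i+1}=\e_i/2.
\]
Finally, let $\e=\sigma_{p+1}$ and $\Lambda(x)=y_0+\sum_iu_i\Lambda_i(x^{(i)})$.

(i) Conditionally on all choices made before $\Lambda_i'$, the number $\Lambda_i(x^{(i)})$ is uniform on $[N^{\sigma_i}]$ up to an error $O(N^{-\e})$. Up to the same error, $\Lambda(x)-y_0$ is therefore independent of $y_0$. It is also $O(N^{\sigma/2+2\upsilon})$, and the claim follows.

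(ii) Let $x,x'$ differ in one coordinate of the $i$-th group. The parameters of $\Phi_i$, including $y_j=\Lambda_j(x^{(j)})$ for $j>i$, are the same at $x$ and $x'$ and lie in $[N^{\e_i}]$. So the inductive hypothesis controls the contribution of $\Phi_i$. Each deleted term is $\xi Q_i^D$, with $\xi\in\Gamma$, times an integer of size $O(U^{2d})$. By Lemma \ref{lem:Q}(i) it contributes $O(U^{-d})$.

(iii) Let $\Gamma_i$ be the family associated with $\Phi_i$. We claim that, for a constant $A_i$ depending only on the constants chosen before it, $u_i\beta$ is likely to be $A_i$-free from $\Gamma_i$. If $D=1$ then $\Gamma_i$ is empty, and this follows from Lemmas \ref{lem:Q}(ii) and \ref{lem:adjoin}(ii) with $u=\kappa_i$.

If $D\ge2$, the same lemmas show that $u_i\beta$ is likely to be $O(1)$-free from $\bigcup_{s\le2d}u_i^s\Gamma$. Now apply Lemma \ref{lem:adjoin}(i) successively with $u$ equal to
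\[
y_0,\quad\kappa_j\ (j\ne i),\quad\Lambda_1'(0),\ \kappa_1',\ \dots,\ \Lambda_{i-1}'(0),\ \kappa_{i-1}'.
\]
Each time, $\Gamma'$ is the family obtained so far. For $u=\kappa_j$ we also multiply it by the powers of $Q_j$, and for $u=\kappa_j'$ by the monomials in the non-constant coefficients of $\Lambda_j'$, of degree at most $2d$. Conditionally on these data, $u$ is uniform up to an error $O(N^{-\e})$. We conclude that $u_i\beta$ is likely to be $O(1)$-free from all products of an element of $\Gamma$ with a monomial of degree at most $2d$ in $y_0$, the $u_j$, and the coefficients of $\Lambda_1,\dots,\Lambda_{i-1}$. Each element of $\Gamma_i$ is a sum of boundedly many such products, which proves the claim.

By induction, $K'u_i\beta$ is likely to be $O(1)$-free for each non-constant coefficient $K'$ of $\Lambda_i'$. By Lemma \ref{lem:adjoin}(ii), so is $\kappa_i'K'u_i\beta$. The numbers $\kappa_i'K'u_i$ are the coefficients $K_1,\dots,K_M$.
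\end{proof}

\subsection{Reduction to the linear case}

\begin{proof}[Proof of \eqref{eq:A2}]
Put $\beta=\varphi_1(n)/k^{J_1}$. For a large constant $A$, it is likely that $\beta$ is $A$-free from $\varphi_1(n),\dots,\varphi_d(n)$. Indeed, a relation of height $H$ has the form $\sum_{s\ge1}\theta_s\varphi_s(n)$, with $\theta_1=mk^{-J_1}+m_1k^{-j}$. If $0<qm<k^{J_1-J_0}$ then $\norm{q\theta_1}\ge k^{-J_1}$. By Lemma \ref{lem:taylor}, each of the $O(H^{d+1}\log N)$ relations is within $H^{-d-2}$ of an integer with probability $O(H^{-d-2})$.

For each $n$, apply Proposition \ref{prop:box} with $I=[0,J_0)$, $\sigma=\sigma_0$ and
\[
\Phi(y,z)=\sum_{s\le d}\varphi_s(n)(y+z)^s.
\]
We obtain $\e$, $A'$, blocks $I_a$ and a random form $\Lambda$. Now fix a sufficiently small $\eta$, and from here on let $H=k^L\asymp N^{2\eta}$. None of these choices depends on $\ell$. Let $\delta\in[N^{-\eta},1]$ be a parameter.

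\emph{Step 1: the variables.} The window is $I_*=[J_1-L,J_1)$. The rest of $[J_0,J_2)$ is covered by a bounded number of non-empty blocks
\[
I_b'=[J_1+(b-1)L,\ J_1+bL)\cap[J_0,J_2),\qquad b\ne0.
\]
All remaining digits, from $J_2$ upwards, form one last block. Given $n$ and $\Lambda$, choose independently and uniformly $x_a\in[N^\e]$ and
\[
z_b\in\mathcal B_b=\{z\in[Z]:\norm{\beta H^{-b}z}\le\delta/H\},\qquad Z=N^{\e/2}.
\]
Put $h=\Lambda(x)+\sum_bz_b$. By Proposition \ref{prop:box}(i), the law of $n+h$ is within $O(N^{-\e/2})$ of that of $n$. It therefore suffices to estimate
\[
\Sigma=\EE\prod_{i<\ell}f_i(\floor{\varphi(n+h+i)}).
\]

Assign the variable $x_a$ to $I_a$, the variable $z_b$ to $I_b'$, and $x_1$ to the last block. For each of these blocks $I$, replacing its variable by $0$ changes $\varphi(n+h+i)$ by an amount $v$ with $|v|_I\ll\delta$. For $I_a$ this follows from \eqref{eq:taylor} and Proposition \ref{prop:box}(ii) with $z=i+\sum_bz_b$. For $I_b'$ it follows from \eqref{eq:taylor} and the definition of $\mathcal B_b$. For the last block, use $|v|\ll N^{\gamma-1+\sigma_0}$.

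\emph{Step 2: spreading in the window.} We claim that it is likely that $(n,\Lambda)$ has the following property: each of $\beta K_ax_a$ and $\beta z_b$ lies in any given arc of length $1/H$ with conditional probability $O(1/(\delta H))$.

If $K_a\beta$ is $A'$-free, then $|\EE e(m\beta K_ax_a)|\ll H^{A'}N^{-\e}\le1/H$ for $1\le m\le H$, and Fej\'er's bound applies.

For $z_b$, let $0<|m|<H$ and $|m'|<H$. The number $\theta=(m+m'H^{-b})k^{-J_1}$ satisfies $H^{-1}k^{-J_1}\le|\theta|\le2Hk^{-J_0}$. By Lemma \ref{lem:taylor}, it is likely that $\norm{(m+m'H^{-b})\beta}\ge H^{-4}$ for all such $m,m'$ and all $b$. In that case the kernel $\mathcal K(x)=|\EE_{m\in[H]}e(mx)|^2$ satisfies, for each $w\in\TT$,
\[
\EE_{z\in[Z]}\mathcal K(\beta H^{-b}z)\mathcal K(\beta z-w)=H^{-1}\EE_{z\in[Z]}\mathcal K(\beta H^{-b}z)+O(H^4/Z).
\]
An arc of length $\delta/H$ contains $\beta H^{-b}z$ for at most $\#\mathcal B_b$ values $z\in[Z]$, as one sees by subtracting the least of them. Hence $\#\mathcal B_b\gg\delta Z/H$, and the average on the right is $O(\#\mathcal B_b/(\delta Z))$. Since $\mathcal K(x)\gg1$ for $\norm x\le1/(2H)$, the claim follows when $\delta\le1/2$, which we may assume.

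Let $\Xi_1,\dots,\Xi_M$ be the variables $\beta K_ax_a$ and $\beta z_b$, each with an independent uniform element of $[0,\delta/H]$ added to it. Their number $M$ is independent of $\ell$. When $(n,\Lambda)$ has the above property, their conditional densities on $\TT$ are $O(\delta^{-2})$. Similarly, let $y$ be $\beta$ plus an independent uniform element of $[0,\delta/H]$. By Lemma \ref{lem:taylor}, the unconditional density of $y$ on $\TT$ is $O(\delta^{-1})$.

\emph{Step 3: elimination.} By \eqref{eq:taylor}, with $w=\varphi(n)/k^{J_1}+\beta K_0$ we have
\begin{equation}\label{eq:window}
\varphi(n+h+i)/k^{J_1}=w+\Xi_1+\dots+\Xi_M+iy+O(\ell\delta/H).
\end{equation}
We modify the digits of each $\varphi(n+h+i)$ as follows. In $I_*$ we use the digits given by the main term of \eqref{eq:window}. In each other block we use the digits obtained when its variable is set to $0$. By Step 1 and Lemma \ref{lem:carry}, this changes $\Sigma$ by $O(\ell^2\delta^c)$.

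Next, split the expectation according to the images in $\cS$ of all blocks other than $I_*$, for all $i<\ell$. This gives at most $C^\ell$ terms. Each is the expectation of
\[
g_y(w+\Xi_1+\dots+\Xi_M),\qquad g_y(x)=\prod_{i<\ell}F_{f_i}\big(\mu_i\cl{(k^L(x+iy))_L}\nu_i\big),
\]
with fixed $\mu_i,\nu_i\in\cS$, multiplied by indicator functions. Given $n$, $\Lambda$ and $y$, each indicator is independent of one of the $M$ variables, where we group $x_a$ or $z_b$ with the noise added to it. Apply \eqref{eq:box} and \eqref{eq:dom} conditionally, and then H\"older's inequality and the density bound for $y$. The term is
\[
\ll N^{-\eta/2}+\Big(\delta^{-4M-1}\int_\TT\norm{g_y}_{U^M}^{2^M}\,dy\Big)^{1/2^M}.
\]
Since $L\asymp\log N$, Corollary \ref{cor:gowers} gives
\[
|\Sigma|\le C^\ell\big(\delta^c+\delta^{-C}N^{-c/\log\ell}\big).
\]
It remains to take $\delta=N^{-c'/\log\ell}$ with a sufficiently small $c'>0$.
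\end{proof}

\section{Subword complexity}

In this section we prove Theorem \ref{thm:B}. Throughout, $\varphi(x)=x^\gamma$ and $D=\floor\gamma$.

\subsection{Lower bound}
Let $a$ be $k$-automatic. We use the following result from \cite[Sec.\ 3]{KM}. There are a set $\Theta$ of $r$ letters, numbers $\alpha_\omega\in(0,1]$ and a $k$-automatic set $Q$ such that the sequences
\[
f_\omega=1_Q\cdot(1_{a=\omega}-\alpha_\omega),\qquad\omega\in\Theta,
\]
are Gowers uniform, and hence balanced. The set $Q$ is defined by prescribing the first digits, the last digits, the length of the expansion modulo an integer, and a residue to a modulus coprime to $k$. In particular, for some integers $u,q\ge1$, $K\ge2$ and $b$, it contains all $n\equiv b\bmod q$ in $[uK^j,(u+1)K^j)$, for all large $j$.

Let $x\in\Theta^\ell$. Write $1_Q1_{a=x(i)}=\alpha_{x(i)}1_Q+f_{x(i)}$, expand the product over $i$ and apply Theorem \ref{thm:A}. In either of its two averages, the frequency of $x$ is at least
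\begin{equation}\label{eq:lower}
c^\ell\,\mathbb P(\text{all $\ell$ arguments lie in }Q)-C^\ell N^{-c/\log\ell}.
\end{equation}
We check that the probability is $\gg\ell^{-C}$ along a geometric sequence of values $N\ge\ell^{C'}$. For progressions take $N=(u+1)K^j$; the probability is then $\gg1/\ell$.

For $\floor{n^\gamma}$ take $N=2\lceil(uK^j)^{1/\gamma}\rceil$ and consider $n\in[N/2,(1+c)N/2)$. By Lemma \ref{lem:taylor} and the Erd\H os--Tur\'an--Koksma inequality, the points $(\varphi_s(n)/q)_{s\le D}\in\TT^{D+1}$ have discrepancy $O(N^{-c})$. So for a proportion $\gg\ell^{-C}$ of these $n$, the number $\varphi(n)$ lies in $[b+\frac13,b+\frac23]+q\ZZ$, and $\varphi_s(n)$ lies within $\ell^{-s}/(10D)$ of $q\ZZ$ for $1\le s\le D$. Taylor's formula then gives $\floor{\varphi(n+i)}\in Q$ for all $i<\ell$.

Taking $\log N$ to be a large multiple of $\ell\log\ell$, we see that \eqref{eq:lower} exceeds $1/N$. This is more than the contribution of progressions with difference $0$, and both (i) and (ii) follow.

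\subsection{Upper bound}
Starting positions $n\le\ell^C$ account for polynomially many words. For larger $n$, the function $i\mapsto(n+i)^\gamma$ is within $1/10$ of a real polynomial $R$ of degree $D$ on $[\ell]$.

By recurrence applied to the leading coefficient, $[\ell]$ can be split into $O(\ell^{1-c})$ progressions on each of which $R$ agrees modulo $1$ with a polynomial of lower degree, up to an error $O(\ell^{-c})$. Iterating, we obtain $O(\ell^{1-c})$ progressions on each of which $R$ stays in an arc of length $2^{-D-2}$. On such a progression write $R=R_1+R_2$, where $R_1$ takes integer values and $R_2$ takes values in an interval of this length. The differences of $R_1$ of order $D+1$ are integers of modulus less than $1$, so $R_1$ is a polynomial of degree at most $D$.

The values of $(n+i)^\gamma-R_1$ on the progression lie in an interval of length less than $1$. As a function of a real variable, it takes each value at most $D+1$ times, because its derivative of order $D+1$ does not vanish. After splitting each progression into $O(1)$ pieces, $\floor{(n+i)^\gamma}$ is therefore an integer-valued polynomial of degree at most $D$ in the parameter of each piece. If the piece has more than $D$ terms, the forward differences of orders $0,\dots,D$ at its first point are positive, because $n$ is large. So this polynomial maps $\NN_0$ to $\NN_0$.

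Fix $\e>0$. By \eqref{eq:KM}, at most $C_\e r^T\exp(\e T)$ words can appear on a piece with $T$ terms. There are $\ell^{O(\ell^{1-c})}$ possible partitions, so the total number of subwords is at most
\[
\ell^C+\ell^{O(\ell^{1-c})}C_\e^{O(\ell^{1-c})}r^\ell\exp(\e\ell).
\]
Since $\e$ was arbitrary, this completes the proof of Theorem \ref{thm:B}. \qed

\end{document}
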